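# Every classical dynamical r-matrix can be quantized

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a finite-dimensional Lie algebra, $\mathfrak h\subset\mathfrak g$ any subalgebra, and $Z\in(\wedge^3\mathfrak g)^{\mathfrak g}$. We prove that every solution of the classical dynamical Yang–Baxter equation with right-hand side $Z$ is the classical limit of a dynamical twist, and we classify these twists. Every dynamical $r$-matrix whose symmetric part is an invariant tensor is the classical limit of a solution of the quantum dynamical Yang–Baxter equation. No non-degeneracy, triangularity, commutativity or reductivity is assumed. This proves the existence conjecture of Enriquez and Etingof and the classification conjecture of Xu.

## 1. Results

### 1.1. Definitions

The ground field $k$ has characteristic zero. Fix a basis $(h_i)$ of $\mathfrak h$. For $x\in\mathfrak h$, let $\lambda_x$ be the corresponding linear function on $\mathfrak h^*$, and put $\partial_i=\partial/\partial\lambda_{h_i}$.

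Let $\Sigma\subset\mathfrak h^*$ be nonempty. Let $\mathcal O$ be a subalgebra of $\prod_{\nu\in\Sigma}k[[\lambda-\nu]]$ that contains the polynomials and is stable under the $\partial_i$. This covers smooth, holomorphic and regular functions on open sets, and formal power series at a point. The Lie algebra $\mathfrak h$ acts on $\mathcal O$ by $x\cdot f=\sum_j\lambda_{[x,h_j]}\partial_jf$.

Embed $\wedge^n\mathfrak g$ in $\mathfrak g^{\otimes n}$ by $\mathrm{Alt}=\sum_\sigma\mathrm{sgn}(\sigma)\sigma$. For $r\in\wedge^2\mathfrak g$, the Schouten bracket then satisfies
$$\tfrac12[r,r]=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}].$$
Put $\partial a=\sum_ih_i\wedge\partial_ia$. A *classical dynamical $r$-matrix* for $Z$ is an element $r\in(\mathcal O\otimes\wedge^2\mathfrak g)^{\mathfrak h}$ with
$$\partial r+\tfrac12[r,r]=Z.\tag{1}$$
We also consider solutions $r_\hbar\in(\mathcal O\otimes\wedge^2\mathfrak g)^{\mathfrak h}[[\hbar]]$ of (1). Their *gauge transformations* are
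$$r_\hbar\mapsto e^{\mathrm{ad}f}r_\hbar-\frac{e^{\mathrm{ad}f}-1}{\mathrm{ad}f}\,\partial f,\qquad f\in\hbar(\mathcal O\otimes\mathfrak g)^{\mathfrak h}[[\hbar]].\tag{2}$$

Give $\mathcal O[[\hbar]]$ the PBW star product $*$. It is determined by $\lambda_x*\lambda_y-\lambda_y*\lambda_x=\hbar\lambda_{[x,y]}$ and $\lambda_x^{*n}=\lambda_x^n$, and its coefficients are bidifferential operators with polynomial coefficients [G]. For abelian $\mathfrak h$ it is the ordinary product. The shift
$$\rho(f)=f(\lambda+\hbar h)=\sum\frac{\hbar^n}{n!}\,\partial_{i_1}\cdots\partial_{i_n}f\otimes h_{i_1}\cdots h_{i_n}$$
is an equivariant coaction of $U\mathfrak h$ and an algebra homomorphism.

For a Hopf algebra $H\supset U\mathfrak h$, put
$$A_n(H)=(\mathcal O\otimes H^{\otimes n})^{\mathfrak h}[[\hbar]].$$
We use the usual superscript notation, with $\mathcal O$ in slot $0$. For example, $J^{0,12,3}=(\Delta\otimes1)J$ and $J^{01,2,3}=J^{23}(\lambda+\hbar h^{(1)})$. An element is *normalized* if it is $1$ modulo $\hbar$ and the counit in any one $H$-factor sends it to $1$.

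An *associator* is a normalized $\Phi\in(U\mathfrak g^{\otimes3})^{\mathfrak g}[[\hbar]]$ satisfying the pentagon equation. A *dynamical twist* for $\Phi$ is a normalized $J\in A_2(U\mathfrak g)$ with
$$\Phi\,J^{0,12,3}J^{0,1,2}=J^{0,1,23}J^{01,2,3}.\tag{3}$$
It is *equivalent* to
$$T\bullet J=T^{0,12}\,J\,(T^{0,1}T^{01,2})^{-1}\tag{4}$$
for each normalized $T\in A_1(U\mathfrak g)$. Reversing the order of the tensor factors gives the conventions of [C].

### 1.2. Main theorems

**Theorem A.** For every $(\mathfrak g,Z)$ there is an associator $\Phi=1+\hbar^2\Phi_2+\cdots$, with $\mathrm{Alt}\,\Phi_2=Z$ and with $\Phi=1$ if $Z=0$, having the following property. For every $\mathfrak h$ and $\mathcal O$ there is a bijection
$$\frac{\{\text{solutions }r_\hbar\text{ of (1)}\}}{\text{gauge transformations}}\;\longleftrightarrow\;\frac{\{\text{dynamical twists }J\text{ for }\Phi\}}{\text{equivalence}},$$
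under which $J-J^{21}\equiv\hbar r_\hbar\pmod{\hbar^2}$. In particular, every classical dynamical $r$-matrix has a dynamical twist quantization.

For $t\in(S^2\mathfrak g)^{\mathfrak g}$, the function $r+t/2$ solves the unmodified classical dynamical Yang–Baxter equation exactly when $r$ solves (1) with $Z=\frac14[t^{12},t^{23}]$.

**Theorem B.** Let $Z=\frac14[t^{12},t^{23}]$. There is an invariant $R=1+\hbar t/2+\cdots$ making $(U\mathfrak g[[\hbar]],\Delta,\Phi,R)$ quasitriangular. If $J$ quantizes $r$, then
$$\mathcal R=(J^{21})^{-1}RJ=1+\hbar(r+t/2)+O(\hbar^2)$$
satisfies the quantum dynamical Yang–Baxter equation
$$\mathcal R^{12}(\lambda+\hbar h^{(3)})*\mathcal R^{13}(\lambda)*\mathcal R^{23}(\lambda+\hbar h^{(1)})=\mathcal R^{23}(\lambda)*\mathcal R^{13}(\lambda+\hbar h^{(2)})*\mathcal R^{12}(\lambda).$$

**Corollary C** (the conjecture in [X1, §6]). Let $\mathfrak h$ be abelian. Every triangular ($Z=0$) dynamical $r$-matrix $r$ is quantizable in the sense of [X1]. Its quantizations are classified by the triangular dynamical $r$-matrices $r+O(\hbar)$, modulo gauge transformations equal to $1$ modulo $\hbar$.

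The associator cannot be prescribed arbitrarily. For abelian $\mathfrak g$, $\mathfrak h=0$ and $0\ne Y\in\wedge^3\mathfrak g$, the associator $\exp(\hbar^3Y)$ admits no twist. We do not claim that the $\Phi$ in Theorem B is the Knizhnik–Zamolodchikov associator of $t$.

### 1.3. Previous results

The strongest earlier results known to me are the following.

- For $Z=0$ and abelian $\mathfrak h$, Xu [X1] proved existence for non-degenerate and splittable $r$, and classification for non-degenerate $r$. Etingof and Nikshych [EN] treated completely degenerate $r$.
- Alekseev and Calaque [AC] extended the non-degenerate case to nonabelian $\mathfrak h$.
- For $Z=0$ and $r$ formal at the origin, Calaque [C] proved existence and classification when $\mathfrak h$ has an invariant complement. He also proved existence when $\mathfrak h$ is abelian and has a complementary subalgebra.
- For $Z\ne0$, Etingof, Schedler and Schiffmann [ESS] treated Schiffmann's $r$-matrices for semisimple $\mathfrak g$. Enriquez and Etingof [EE1, EE2] treated $\mathfrak h=\mathfrak g$ and several explicit families.
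- Building on the non-dynamical case [EH], Halbout [H] treated abelian $\mathfrak h$ with an invariant complement. He assumes that $Z$ is the Schouten square of a constant bivector, and allows a deformation of $\mathfrak g$.

Esposito, Nest, Schnitzer and Tsygan [ENST] recently proved a formality theorem for Poisson manifolds with momentum maps. It may give another approach when $Z=0$; we do not use it.

General existence was asked in [X1] and in [X2, Questions 1 and 3]. It is Conjecture 0.1 of [C], attributed there to Enriquez and Etingof. Dolgushev [Do, §6] suspected that it fails even for $Z=0$ and abelian $\mathfrak h$.

### 1.4. Method

We embed $U\mathfrak g$ in a dg Hopf algebra $H$ that is equivariantly homotopy equivalent to it and is cofree as a coalgebra. Solutions of (1) become curved Maurer–Cartan elements in $A_1(H)$. All such elements are gauge equivalent, and the coboundary of the gauge transformation gives the twist.

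Applying Etingof–Kazhdan theory to the Harrison complex of a Gerstenhaber algebra is Tamarkin's idea [T], also used in [H]. Section 4 borrows induced modules for split pairs from [ATL], and an observation on cocommutative coalgebras from [EK, Š]. Section 6 combines the fusion bivector of [AKM] with the Eckmann–Hilton argument of [JS].

## 2. Preliminaries

The Koszul sign rule is used throughout, and $\tau$ denotes the flip. Tensor products over $k[[\hbar]]$ are completed. Sums in Sweedler notation are omitted.

### 2.1. A commutation rule

**Lemma 2.1.** If $a\in A_m(H)$ and $b\in A_n(H)$, then $a^{0,1,\dots,m}$ and $b^{01\dots m,\,m+1,\dots,m+n}$ graded-commute.

*Proof.* Write $\rho(f)=f_{(0)}\otimes f_{(1)}$. The identity $f*f'=(f_{(1)}\cdot f')*f_{(0)}$ holds for linear $f$ and is multiplicative in $f$. It therefore holds for polynomials. Being an identity of bidifferential operators, it holds on $\mathcal O$.

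Write $a=a'\otimes a''$, and map $U\mathfrak h$ diagonally into $H^{\otimes m}$. Invariance gives $u_1\cdot a'\otimes u_2a''=a'\otimes a''u$ for $u\in U\mathfrak h$. Hence
$$\rho(f)\,a=(f_{(1)}\cdot a')*f_{(0)}\otimes f_{(2)}a''=a'*f_{(0)}\otimes a''f_{(1)}=a\,\rho(f).\qquad\square$$

It follows that (4) defines a group action on degree-zero elements, for any $H$. Replacing $J$ by $T\bullet J$ multiplies both $J^{0,12,3}J^{0,1,2}$ and $J^{0,1,23}J^{01,2,3}$ by $T^{0,123}$ on the left and by $(T^{0,1}T^{01,2}T^{012,3})^{-1}$ on the right.

### 2.2. The Etingof–Kazhdan theorem

A *Drinfeld–Yetter (DY) module* over a graded Lie bialgebra $(\mathfrak a,\delta)$ is an $\mathfrak a$-module $V$ with a map $\kappa:V\to\mathfrak a\otimes V$ such that
$$(\delta\otimes1)\kappa=(1-\tau_{12})(1\otimes\kappa)\kappa,\qquad\kappa(xv)=x\,\kappa(v)+\delta(x)(1\otimes v).\tag{5}$$
On $V\otimes W$, let $\Omega$ be the sum of the two operators "coact on one factor, then act on the other". A Drinfeld associator $\varphi$ deforms the DY modules to a braided category, with associativity constraint $\varphi(\hbar\Omega_{12},\hbar\Omega_{23})$ and braiding $\tau e^{\hbar\Omega/2}$.

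A *Yetter–Drinfeld module* over a Hopf algebra is a left module and left comodule in which the coaction of $u\cdot v$ is
$$u_1v_{(-1)}S(u_3)\otimes u_2\cdot v_{(0)}.\tag{6}$$
The braiding is $v\otimes w\mapsto v_{(-1)}\cdot w\otimes v_{(0)}$.

**Theorem 2.2** ([EK]; see [ATL, §§2 and 6]).

1. The space $Q(\mathfrak a)=U\mathfrak a[[\hbar]]$ has a Hopf algebra structure deforming the usual one, with the usual unit and counit. On $\mathfrak a$ it satisfies $\Delta-\Delta^{op}=\hbar\delta+O(\hbar^2)$.
2. For each DY module $V$, the space $\widetilde V=V[[\hbar]]$ is a Yetter–Drinfeld module over $Q(\mathfrak a)$. Its action deforms the given one, and its coaction is $v\mapsto1\otimes v+\hbar\kappa(v)+O(\hbar^2)$. There are maps $j=1+O(\hbar):\widetilde V\otimes\widetilde W\to\widetilde{V\otimes W}$ making $V\mapsto\widetilde V$ a braided tensor functor from the deformed category. If one factor is trivial, then $j=1$.
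3. These structures are universal. Identify $U\mathfrak a$ with $S\mathfrak a$ by symmetrization. On given symmetric powers, the $\hbar^n$-coefficient of each structure map is a fixed finite linear combination of composites of permutations, brackets, actions, and exactly $n$ cobrackets and coactions.

The references use right coactions; the antipode converts them to left ones. Universality means that the theorem holds in symmetric tensor categories, in particular for graded spaces. We write the deformed products and actions with a dot when both kinds occur.

We will use these consequences of (3).

- If $\delta=0$, then $Q(\mathfrak a)$ is undeformed.
- A morphism $\phi:\mathfrak a\to\mathfrak a'$ of Lie bialgebras gives a Hopf morphism $U(\phi)$. A differential on the Lie bialgebra $\mathfrak a$ gives a differential on $Q(\mathfrak a)$.
- Call a map from a DY module over $\mathfrak a$ to one over $\mathfrak a'$ *compatible* if it intertwines the actions and coactions along $\phi$. Compatible maps intertwine the deformed actions, the deformed coactions, and the maps $j$.

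**Lemma 2.3.** If $x\in\mathfrak a$ and $\delta x=0$, then $x$ is primitive in $Q(\mathfrak a)$. Left and right multiplication by $x$, and the action of $x$ on every $\widetilde V$, are undeformed.

*Proof.* Primitivity follows from functoriality for $\ker\delta\subset\mathfrak a$. For the rest we recall the definition of the action.

Let $M=U\mathfrak a$ be the DY module with $\kappa(1)=0$. Let $M^\vee$ be the dual of the opposite Verma module. It has a product $m$, a unit spanning a trivial DY module, and an $\mathfrak a$-invariant augmentation $\mathrm{ev}$. One identifies $\widetilde V$ with $\mathrm{Hom}_{DY}(M,M^\vee\otimes V)[[\hbar]]$ by $v\mapsto(\mathrm{ev}\otimes1)v(1)$. Then $Q(\mathfrak a)=\widetilde M$, and the product and action are
$$a\cdot v=(m\otimes1)\,\varphi^{-1}\,(1\otimes v)\,a.$$

Since $\delta x=0$, right multiplication $R_x$ is a DY endomorphism of $M$. The element $x\in\widetilde M$ is the map $u\mapsto1\otimes R_xu$. The associator is trivial when one of its three factors is trivial. Thus, up to Koszul signs, $x\cdot v=v\circ R_x$ and $a\cdot x=(1\otimes R_x)a$. Evaluating at $1$ and applying $\mathrm{ev}$ gives $xv$ and $ax$. $\square$

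## 3. A resolution of $U\mathfrak g$

Let $X=\bigoplus_{n\ge1}\wedge^n\mathfrak g$, with $\wedge^n\mathfrak g$ in degree $n-1$ and with the Schouten bracket. Put $\mu(a\otimes b)=(-1)^{|a|}a\wedge b$, so that $\mu\tau=-\mu$.

Let $\mathfrak a=\mathfrak a(\mathfrak g)$ be the cofree conilpotent Lie coalgebra on $X$, with projection $\mathrm{pr}:\mathfrak a\to X$. It is graded by *length*, the number of letters from $X$. Its graded dual $\mathfrak a^*$ is the free Lie algebra on $X^*$, and $\ker\delta=X$.

Extend the cobracket of $X^*$ to $\mathfrak a^*$ as a 1-cocycle, and extend $\frac12[\,,]\circ\mu^*$ as a derivation. Dualizing gives a bracket and a degree-one coderivation $d$ on $\mathfrak a$, with
$$\mathrm{pr}[a,b]=[\mathrm{pr}\,a,\mathrm{pr}\,b],\qquad\mathrm{pr}\circ d=\tfrac12\mu(\mathrm{pr}\otimes\mathrm{pr})\delta.\tag{7}$$
These make $\mathfrak a$ a dg Lie bialgebra. Indeed, the axioms need only be checked on the generators of $\mathfrak a^*$. There they are the Jacobi identity, the associativity of $\wedge$, and the Leibniz rule.

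Define the *weight* of an element of $\mathfrak a$ as its number of factors from $\mathfrak g$, minus one. Weights are nonnegative. The bracket and $d$ preserve total weight, and $\delta$ lowers it by one. So the $\hbar^n$-coefficient of each structure map of $Q(\mathfrak a)$ lowers weight by $n$, and each series is finite on any given element.

We may therefore **set the deformation parameter equal to $1$**. This gives a dg Hopf algebra $H=H(\mathfrak g)$ over $k$, with underlying complex $S\mathfrak a$. It is functorial in $\mathfrak g$, lies in degrees $\ge0$, and contains $U\mathfrak g$ as a Hopf subalgebra. We write $H^0$ for its degree-zero part, and let $\mathfrak g$ act on $H$ by commutators.

**Proposition 3.1.**

**(a)** As a complex of $\mathfrak g$-modules, $H=U\mathfrak g\oplus H'$, where $H'$ has an equivariant contracting homotopy.

**(b)** As a graded coalgebra with $\mathfrak g$-action, $H$ is isomorphic to the tensor coalgebra $T^c(X)$. Its primitive elements are exactly $X$, and $H^0\cong T^c(\mathfrak g)$.

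**(c)** If $w\in H^0$ and $dw=r\in\wedge^2\mathfrak g$, then $\Delta w-\Delta^{op}w=r\in\mathfrak g\otimes\mathfrak g$.

**(d)** Let $\phi:\mathfrak g\to\mathfrak g'$ be a homomorphism, and let $\psi\in X(\mathfrak g')$ be $\phi(\mathfrak g)$-invariant. Then $\psi$ graded-commutes with the image of $H(\mathfrak g)$ in $H(\mathfrak g')$.

**(e)** The two copies of $H(\mathfrak g)$ in $H(\mathfrak g\oplus\mathfrak g)$ graded-commute.

*Proof.* (a) The complex $\mathfrak a$ is the Harrison complex of the free graded commutative algebra $\wedge\mathfrak g$. Its cohomology is the space of generators $\mathfrak g$, by the Koszulness of the commutative operad [LV].

The differential does not involve the bracket of $\mathfrak g$, so it is $GL(\mathfrak g)$-equivariant. By complete reducibility, $S\mathfrak a$ is the direct sum of $S\mathfrak g$ and a $GL(\mathfrak g)$-equivariantly contractible complex.

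For $x\in\mathfrak g$, the map $\mathrm{ad}\,x$ is a coderivation of $\mathfrak a$. By (7), it is the action of $\mathrm{ad}\,x\in\mathfrak{gl}(\mathfrak g)$. By Lemma 2.3, the same holds for the commutator with $x$ on $H$.

(b) Grade $S\mathfrak a$ by total length; the pieces are finite-dimensional. Cobrackets preserve length, and brackets lower it by one. Thus $\Delta$ does not raise length, so $H$ is conilpotent. The projection $S\mathfrak a\to X$ therefore induces an equivariant coalgebra map $\Pi:H\to T^c(X)$.

The length-preserving part of $\Delta$ consists of the terms without brackets. Its dual is an associative product on $S\mathfrak a^*$, equal to the commutative product plus terms of lower polynomial degree. By Theorem 2.2(1), its commutator on $\mathfrak a^*$ is the Lie bracket. This algebra is thus generated by $\mathfrak a^*$, and hence by $X^*$.

So $(\mathrm{gr}\,\Pi)^*:T(X^*)\to S\mathfrak a^*$ is onto. Since $T(X^*)=U(\mathfrak a^*)$, the PBW theorem gives equal dimensions in each length. Hence $\Pi$ is bijective.

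(c) By (a), two choices of $w$ differ by an element of the cocommutative coalgebra $U\mathfrak g$. Choose $w\in\mathfrak a$ of length two with $\delta w=r$. Then $dw=r$ by (7). Since $w$ has weight one, $\Delta w-\Delta^{op}w=\delta w$ exactly.

(d) The map $\mathrm{ad}\,\psi\circ\mathfrak a(\phi)$ is a coderivation along $\mathfrak a(\phi)$. Its projection to $X(\mathfrak g')$ vanishes by the Leibniz rule, so the map is zero. Now apply Lemma 2.3.

(e) The coalgebra map $\mathfrak a\oplus\mathfrak a\to\mathfrak a(\mathfrak g\oplus\mathfrak g)$ preserves brackets. This can be checked on the generators of the dual, that is, after applying $\mathrm{pr}$, where it is clear. So it suffices to work in $Q(\mathfrak a\oplus\mathfrak a)$.

The two projections give an algebra map $(p_1\otimes p_2)\Delta:Q(\mathfrak a\oplus\mathfrak a)\to Q(\mathfrak a)\otimes Q(\mathfrak a)$. It is bijective, because it is so modulo $\hbar$. It sends the two copies to the two tensor factors, so they commute. Now set $\hbar=1$. $\square$

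From now on $\hbar$ is again a formal variable, and $H$ does not depend on it.

## 4. Shifted primitive elements

Define
$$P=\Big\{\gamma\in(\mathcal O\otimes\mathfrak a)^{\mathfrak h}[[\hbar]]:\ \delta\gamma=\hbar(1-\tau)\sum_ih_i\otimes\partial_i\gamma\Big\},$$
$$\mathcal P=\big\{\Gamma\in A_1(H):\ \Gamma^{0,12}=\Gamma^{0,1}+\Gamma^{01,2}\big\}.$$
By Lemma 2.1, $\mathcal P$ is a dg Lie algebra under the commutator. On $P$ we use the pointwise bracket. This section identifies both with the dg Lie algebra governing (1).

### 4.1. The classical side

**Proposition 4.1.** $P$ is a dg Lie algebra, and
$$\mathrm{pr}:P\to\big((\mathcal O\otimes X)^{\mathfrak h}[[\hbar]],\ \hbar\partial,\ [\,,]\big)$$
is an isomorphism.

*Proof.* Clearly $d$ preserves $P$. Invariance gives $[\gamma,h_i]=\sum_j\lambda_{[h_i,h_j]}\partial_j\gamma$. By the cocycle identity, $\delta[\gamma,\gamma']$ differs from the required expression by
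$$\hbar(1-\tau)\sum_{i,j}\lambda_{[h_i,h_j]}\big(\partial_j\gamma\otimes\partial_i\gamma'+\partial_i\gamma\otimes\partial_j\gamma'\big).$$
This vanishes by antisymmetry in $i,j$.

Let $\xi\in\mathfrak a^*$ act on $\mathcal O[[\hbar]]$ by $\hbar\sum_i\xi(h_i)\partial_i$. The equation defining $P$ says that $\gamma:\mathfrak a^*\to\mathcal O[[\hbar]]$ is a 1-cocycle. Since $\mathfrak a^*$ is free, every linear map on $X^*$ extends uniquely to a cocycle. Its values in length $\ell$ are divisible by $\hbar^{\ell-1}$, so it lies in $(\mathcal O\otimes\mathfrak a)[[\hbar]]$. By uniqueness, invariant maps have invariant extensions.

Thus $\mathrm{pr}$ is bijective. By (7), it preserves brackets and $\mathrm{pr}\,d\gamma=\hbar\,\partial\,\mathrm{pr}\,\gamma$. $\square$

### 4.2. Quantizing the base

Give $\mathfrak h$ the zero cobracket. Its DY modules are the modules over $\mathfrak d=\mathfrak h\ltimes\mathfrak h^*$, with $\kappa v=\sum_ih_i\otimes\xi^iv$ for the dual basis $(\xi^i)$.

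Let $C$ be the cocommutative coalgebra spanned by the functionals $f\mapsto\partial^\alpha f(\nu)$, for $\nu\in\Sigma$. For any vector space $V$,
$$\mathcal O\otimes V\subset\mathrm{Hom}(C,V)=\prod_{\nu\in\Sigma}V[[\lambda-\nu]].$$
Make $C$ a $\mathfrak d$-module coalgebra by $\langle xc,f\rangle=-\langle c,x\cdot f\rangle$ and $\langle\xi^ic,f\rangle=\langle c,\partial_if\rangle$. The identity $\sum_i\big((h_i\cdot f)\partial_if'+\partial_if\,(h_i\cdot f')\big)=0$ says that
$$\Omega\circ\Delta_C=0.\tag{8}$$

Hence the associator and the braiding act trivially on iterated coproducts, and $C$ remains a cocommutative coalgebra in the deformed category. It follows that $\widetilde C$, with coproduct $j^{-1}\Delta_C$, is a braided cocommutative coalgebra in Yetter–Drinfeld modules over $U\mathfrak h[[\hbar]]$. We write
$$\Delta_Cc=c'\otimes c'',\qquad j^{-1}\Delta_Cc=c_1\otimes c_2.$$
Dualizing gives an associative product and a multiplicative coaction:
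$$(f\star f')(c)=f(c_1)f'(c_2),\qquad\rho'(f)(c)=f(c_{(0)})\,c_{(-1)}.$$
By universality, their coefficients are built from the action of $U\mathfrak d$. They are therefore (bi)differential operators with polynomial coefficients, and are defined on $\mathcal O[[\hbar]]$.

**Lemma 4.2.** There is an $\mathfrak h$-equivariant isomorphism $\Theta=1+O(\hbar)$ from $(\mathcal O[[\hbar]],*,\rho)$ to $(\mathcal O[[\hbar]],\star,\rho')$.

*Proof.* The $\hbar^n$-coefficient of $\rho'$ lowers polynomial degree by $n$. Therefore $\rho'(\lambda_x)=\lambda_x\otimes1+\hbar\otimes x$. The action of $\mathfrak h$ on $\widetilde C$ is undeformed, by Lemma 2.3. Pairing the cocommutativity identity $c_1\otimes c_2=(c_1)_{(-1)}c_2\otimes(c_1)_{(0)}$ with $f\otimes\lambda_x$ now gives
$$\lambda_x\star f-f\star\lambda_x=\hbar\,x\cdot f.$$
So on polynomials, $\Theta(\lambda_x^n)=\lambda_x^{\star n}$ defines an equivariant algebra map, equal to $1$ modulo $\hbar$. It intertwines $\rho$ and $\rho'$, since it does so on generators.

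Write $\lambda_x\star f=\lambda_xf+\hbar D_xf$. The series $E(s)=e^{-s\lambda_x}\Theta(e^{s\lambda_x})$ satisfies
$$E(0)=1,\qquad dE/ds=\hbar\,(e^{-s\lambda_x}D_xe^{s\lambda_x})E.$$
By induction, each $\hbar$-coefficient of $E$ is polynomial in $s$, $x$ and $\lambda$. Thus each coefficient of $\Theta$ is a differential operator with polynomial coefficients. So $\Theta$ extends to $\mathcal O[[\hbar]]$, together with the identities just proved. $\square$

### 4.3. Quantizing skew-primitive maps

For a graded $\mathfrak d$-module $W$, let $\mathfrak b(W)=\mathfrak h\ltimes\mathrm{Lie}(W)$, where $\mathrm{Lie}(W)$ is the free Lie algebra. It is a Lie bialgebra with $\delta\mathfrak h=0$ and $\delta w=(1-\tau)\kappa w$. The cocycle extends because $\kappa$ is equivariant, and the co-Jacobi identity holds on generators because the $\xi^i$ commute. Call the number of letters from $W$ the *level*. All structure maps preserve it.

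Fix one such bialgebra $\mathfrak b=\mathfrak h\ltimes\mathfrak n$. Let $B=Q(\mathfrak b)$, with its Hopf projection $p:B\to U\mathfrak h[[\hbar]]$.

For a $\mathfrak d$-module $V$, the induced module $I(V)=U\mathfrak b\otimes_{U\mathfrak h}V$ is a DY module over $\mathfrak b$, with $\kappa$ extended from $V$ by (5). In terms of the double of $\mathfrak b$, it is induced from $\mathfrak h\oplus\mathfrak b^*$. By (5), any compatible map from $V$ to a DY module over $\mathfrak b$ extends to a DY morphism on $I(V)$. Let $\mathbf 1$ be the generator of $I(k)$.

The space
$$N=\{u\in B:(1\otimes p)\Delta u=u\otimes1\}$$
is an $\mathrm{ad}\,\mathfrak h$-stable subalgebra and a left coideal. The projection $N\to B/\overline{B\mathfrak h}$ is bijective, with inverse $u\mapsto u_1S(pu_2)$ [R]. By Lemma 2.3, $B/\overline{B\mathfrak h}=I(k)[[\hbar]]$, and the map $u\mapsto u\cdot\mathbf 1$ on this quotient is the identity modulo $\hbar$. Thus
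$$N\to\widetilde{I(k)},\qquad n\mapsto n\cdot\mathbf 1\tag{9}$$
is bijective.

Let $W$ be any graded $\mathfrak d$-module. Call a homogeneous map $f:W\to\mathfrak n$ *skew-primitive* if it is $\mathfrak h$-equivariant and $\delta f=(1-\tau)(1\otimes f)\kappa$. Shifting the grading of $W$ if necessary, such a map extends to a bialgebra morphism $f_*:\mathfrak b(W)\to\mathfrak b$. By (5), the map $w\mapsto f(w)\mathbf 1$ from $W$ to $I(k)$ is compatible.

Using (9), define $\hat f:\widetilde W\to N$ by
$$\hat f(w)\cdot\mathbf 1=f(w)\mathbf 1.$$
The action is deformed on the left and undeformed on the right. Let $\iota_W$ denote $\hat f$ for the inclusion $f:W\to\mathfrak b(W)$.

**Lemma 4.3.**

**(i)** $\hat f=U(f_*)\circ\iota_W$.

**(ii)** $\iota_W$ is $\mathfrak h$-equivariant, and $\Delta\iota_W(w)=\iota_W(w)\otimes1+w_{(-1)}\otimes\iota_W(w_{(0)})$.

**(iii)** There is an element $\sum D_\alpha\otimes u_\alpha=1\otimes1+O(\hbar)$ of $(U\mathfrak d\otimes U\mathfrak h)[[\hbar]]$ such that $\iota_W(w)=\sum(D_\alpha w)u_\alpha$ for every $W$. If $W$ is trivial, then $\iota_W(w)=w$.

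**(iv)** For skew-primitive $f,f':C\to\mathfrak n$, we have $\widehat{[f,f']}=[\hat f,\hat f']$. The left bracket is pointwise. The right one is the commutator in the convolution algebra $\mathrm{Hom}(\widetilde C,B)$.

*Proof.* (i) The map $U(f_*)$ commutes with $p$, and the induced map between the two modules $I(k)$ is compatible. So the definition of $\hat f$ is natural.

(ii) Write $\iota=\iota_W$. For $x\in\mathfrak h$, we have $[x,\iota(w)]\cdot\mathbf 1=x(w\mathbf 1)=\iota(xw)\cdot\mathbf 1$. This gives equivariance by (9).

For $n\in N$, formula (6) shows that the coaction of $n\cdot\mathbf 1$, followed by $p\otimes1$, is $p(n_1)\otimes n_2\cdot\mathbf 1$. The compatible map $w\mapsto w\mathbf 1$ intertwines the coactions. Hence
$$(p\otimes1)\Delta\iota(w)=w_{(-1)}\otimes\iota(w_{(0)}).$$
Also $(1\otimes p)\Delta\iota(w)=\iota(w)\otimes1$. Since $\iota(w)$ has level one, its coproduct is the sum of these two expressions.

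(iii) The level-one part of $U\mathfrak b(W)$ is $W\otimes U\mathfrak h$, and $\iota_W$ is natural in $W$ by (i). So $\iota_W$ is determined by its value at $1\in W=U\mathfrak d$. Only one letter from $W$ occurs, so the formula does not depend on the degree of that letter. Modulo $\hbar$, the element $w$ lies in $N$ and acts classically. For trivial $W$ this holds exactly, by Lemma 2.3.

(iv) The calculation in Proposition 4.1 shows that $[f,f']$ is skew-primitive.

Define the equivariant map $E_f:C\to I(C)$ by $E_f(c)=f(c')c''$. By (5), with summation over $i$,
$$\kappa E_f(c)=h_i\otimes f(\xi^ic')c''+h_i\otimes f(c')\xi^ic''-f(h_ic')\otimes\xi^ic''-f(\xi^ic')\otimes h_ic''.$$
The last two terms cancel by (8), and the first two equal $h_i\otimes E_f(\xi^ic)$. Thus $E_f$ is compatible. It extends to a DY endomorphism of $I(C)$, which is also $B$-linear on $\widetilde{I(C)}$. We claim that
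$$E_f(c)=\hat f(c_1)\cdot c_2.\tag{10}$$

Let $\sigma:I(C)\to I(k)\otimes I(C)$ be the DY morphism extending $c\mapsto\mathbf 1\otimes c$. Let $\pi:I(C)\to C$ be the projection onto level zero, and put $\Psi=(1\otimes\pi)j^{-1}\sigma$. Modulo $\hbar$, the map $\Psi$ is the identity of $U\mathfrak n\otimes C$, so it is injective.

The map $j^{-1}\sigma$ is $B$-linear and sends $c$ to $\mathbf 1\otimes c$. So for $n\in N$,
$$\Psi(n\cdot c)=n_1\cdot\mathbf 1\otimes p(n_2)c=n\cdot\mathbf 1\otimes c.$$
On the other hand,
$$\sigma E_f(c)=f(c')\mathbf 1\otimes c''+\mathbf 1\otimes E_f(c).$$
The first term is the image of $\Delta_Cc\in C\otimes C$ under a pair of compatible maps. The second is the image of $1\otimes c\in k\otimes C$ under another such pair. Compatible maps intertwine $j$, so
$$j^{-1}\sigma E_f(c)=f(c_1)\mathbf 1\otimes c_2+\mathbf 1\otimes E_f(c).$$
Since $\pi E_f=0$, we get $\Psi E_f(c)=\hat f(c_1)\cdot\mathbf 1\otimes c_2$. This proves (10).

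Now compute $E_{f'}E_f(c)$ in two ways: from the definition using $\mathfrak b$-linearity, and from (10) using $B$-linearity. Apply the DY morphism $I(C)\to I(k)$ induced by the counit. After cancelling a common Koszul sign,
$$f(c')f'(c'')\mathbf 1=\hat f(c_1)\cdot\hat f'(c_2)\cdot\mathbf 1.$$
Take graded commutators and use (9). $\square$

### 4.4. The comparison

**Proposition 4.4.** There is a $k[[\hbar]]$-linear isomorphism of dg Lie algebras $q:P\to\mathcal P$. It satisfies $q(\gamma)\equiv\gamma\pmod\hbar$ and fixes the constant elements $X^{\mathfrak h}$.

*Proof.* By Lemma 4.2, we may define $\mathcal P$ using $(\star,\rho')$. The product on $A_1(H)$ is then convolution on $\widetilde C$.

View $\gamma\in P$ of degree $m$ as a map $C[-m]\to\mathfrak a[[\hbar]]$. It extends to a Lie morphism $\gamma_*:\mathfrak b(C[-m])\to\mathfrak a[[\hbar]]$ with
$$\delta\gamma_*=\hbar(\gamma_*\otimes\gamma_*)\delta.$$
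By the homogeneity in Theorem 2.2(3), $U(\gamma_*)$ is a Hopf morphism from $Q(\mathfrak b(C[-m]))$ to $H[[\hbar]]$. Put
$$q(\gamma)=U(\gamma_*)\circ\iota_{C[-m]}=\sum(\gamma\circ D_\alpha)\,u_\alpha.$$

Precomposition with $D_\alpha$ is a differential operator with polynomial coefficients, so $q(\gamma)\in(\mathcal O\otimes H)[[\hbar]]$. The formula shows that $q$ is linear, commutes with $d$, and is the identity modulo $\hbar$. A constant $\gamma$ factors through the counit $C\to k$, so $q$ fixes it. By Lemma 4.3(ii), $q(\gamma)\in\mathcal P$.

Two elements $\gamma,\gamma'$ similarly define a Hopf morphism from $Q(\mathfrak b(C[-m]\oplus C[-m']))$ to $H[[\hbar]]$. Apply it to Lemma 4.3(iv) for the two inclusions of $C$. By Lemma 4.3(i), the result is $q[\gamma,\gamma']=[q\gamma,q\gamma']$.

Finally, $P/\hbar P=(\mathcal O\otimes X)^{\mathfrak h}$, so $q$ is injective. The leading coefficient of any element of $\mathcal P$ is primitive, so it lies in $(\mathcal O\otimes X)^{\mathfrak h}$ by Proposition 3.1(b). Successive approximation shows that $q$ is onto. $\square$

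## 5. Proof of Theorem A

For $x$ of degree one and $g$ invertible of degree zero, put $x^g=g^{-1}dg+g^{-1}xg$. This is a right action.

**Lemma 5.1.** Let $A$ be a dg algebra over $k[[\hbar]]$ whose underlying complex is $A_0[[\hbar]]$, where $A_0$ has no cohomology in degrees $1$ and $2$. Let $m\ge1$, and let $z\in\hbar^mA^2$ be closed and central. Then $dx+x^2=z$ has a solution in $\hbar^mA^1$. Any two such solutions are related by some $g\in1+\hbar^mA^0$.

*Proof.* For $x\in\hbar A^1$, the error $y=dx+x^2-z$ satisfies $dy+[x,y]=0$. Its leading coefficient is therefore closed, hence exact, and can be removed by correcting $x$ in that order. Start from $x=0$ and iterate.

For two solutions, $d(x'-x)=x^2-x'^2$. So the leading term of $x'-x$ is closed, and equals $\hbar^ndw$ for some $w$. Replace $x$ by $x^{1+\hbar^nw}$, which is again a solution because $z$ is central, and iterate. $\square$

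By Proposition 3.1(a), the lemma applies to $A_n(H)$. It also applies to the invariants of $H^{\otimes n}[[\hbar]]$ under any subalgebra of $\mathfrak g$. The equivariance of the contraction is what makes a reductivity assumption unnecessary.

**Step 1: the associator.** Put $z=\hbar^2Z\in H[[\hbar]]$. It is closed and primitive, and it is central by Proposition 3.1(d). Choose a $\mathfrak g$-invariant $e=O(\hbar^2)$ with
$$de+e^2=z.$$
Let $e_{[n]}\in H^{\otimes n}[[\hbar]]$ be the sum of the copies of $e$ in the $n$ factors. For an invertible $K\in A_n(H)$ of degree zero,
$$(e_{[n]})^K=e_{[n]}\iff K\in A_n(U\mathfrak g).\tag{11}$$
Indeed, the left side is the linear equation $dK+[e_{[n]},K]=0$. Elements of $A_n(U\mathfrak g)$ solve it, since $e$ commutes with $\mathfrak g$. Conversely, the leading coefficient of any solution is $d$-closed, so it lies in $A_n(U\mathfrak g)$. Subtract it and iterate.

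Both $\Delta e$ and $e_{[2]}$ solve $dx+x^2=\Delta z$. Choose a $\mathfrak g$-invariant $F=1+O(\hbar^2)$ with
$$(\Delta e)^F=e_{[2]}.$$
Rescale $F$ so that $(\epsilon\otimes\epsilon)F=1$. The elements $a=(1\otimes\epsilon)F$ and $b=(\epsilon\otimes1)F$ fix $e$, so they lie in $(U\mathfrak g)^{\mathfrak g}[[\hbar]]$. Replacing $F$ by $F(a\otimes b)^{-1}$ makes it normalized. Set
$$\Phi=(F^{1,23}F^{2,3})^{-1}F^{12,3}F^{1,2}.$$

Both $F^{12,3}F^{1,2}$ and $F^{1,23}F^{2,3}$ carry $(\Delta\otimes1)\Delta e$ to $e_{[3]}$. By (11), $\Phi\in(U\mathfrak g^{\otimes3})^{\mathfrak g}[[\hbar]]$.

The element $\Phi$ is a Drinfeld twist of the trivial associator of $H^0[[\hbar]]$. It therefore satisfies the pentagon equation for the coproduct $F^{-1}\Delta(\cdot)F$ [Dr]. This coproduct equals $\Delta$ on $U\mathfrak g$, because $F$ is invariant. So $\Phi$ is an associator, independent of $\mathfrak h$ and $\mathcal O$. If $Z=0$, take $e=0$ and $F=1$.

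**Step 2: the classical moduli set.** Let
$$\mathrm{MC}=\{\Gamma\in\hbar\mathcal P^1:d\Gamma+\Gamma^2=z\},\qquad\mathcal S=\exp(\hbar\mathcal P^0).$$
By Propositions 4.1 and 4.4, the map $r_\hbar\mapsto q(\mathrm{pr}^{-1}(\hbar r_\hbar))$ is a bijection from the solutions of (1) onto $\mathrm{MC}$. It identifies the gauge transformations (2) with the action of $\mathcal S$, since
$$\Gamma^{\exp(-f)}=e^{\mathrm{ad}f}\Gamma-\frac{e^{\mathrm{ad}f}-1}{\mathrm{ad}f}\,df.$$
The counit vanishes on $\mathcal P$, so the elements of $\mathcal S$ are normalized.

**Step 3: a correspondence.** For a normalized $g\in A_1(H^0)$, put
$$\Gamma_g=e^g,\qquad J_g=F^{-1}(g\bullet1)=F^{-1}g^{0,12}(g^{0,1}g^{01,2})^{-1}.$$
The choice of $F$ and Lemma 2.1 give, respectively,
$$\Gamma_g^{0,12}=(e_{[2]})^{F^{-1}g^{0,12}},\qquad\Gamma_g^{0,1}+\Gamma_g^{01,2}=(e_{[2]})^{g^{0,1}g^{01,2}}.$$
By (11), it follows that
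$$\Gamma_g\in\mathrm{MC}\iff J_g\in A_2(U\mathfrak g).$$
Let $\mathcal E$ be the set of $g$ satisfying these conditions.

For $J\in A_2(U\mathfrak g)$, invariance of $F$ shows that $F^{1,2}$ commutes with $J^{0,12,3}$ and that $F^{2,3}$ commutes with $J^{0,1,23}$. So $J$ satisfies (3) if and only if $K=FJ$ satisfies
$$K^{0,12,3}K^{0,1,2}=K^{0,1,23}K^{01,2,3}.\tag{12}$$
By §2.1, the action $\bullet$ preserves (12), so $g\bullet1$ is a solution. Hence $J_g$ is a dynamical twist for every $g\in\mathcal E$.

**Step 4: the map $g\mapsto\Gamma_g$.** Let $\mathcal T$ be the group of normalized elements of $A_1(U\mathfrak g)$. By Lemma 5.1, each $\Gamma\in\mathrm{MC}$ equals $e^g$ for some $g\equiv1\pmod\hbar$. By (11), we may normalize $g$ by replacing it with $\epsilon(g)^{-1}g$.

Again by (11), $e^{g'}=e^g$ exactly when $g'g^{-1}\in\mathcal T$. Thus
$$\mathcal T\backslash\mathcal E\cong\mathrm{MC}.$$
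Moreover $J_{Tg}=T\bullet J_g$, because $F$ commutes with $T^{0,12}$.

**Step 5: the map $g\mapsto J_g$.** We first show that every normalized solution $K\in A_2(H^0)$ of (12) has the form $g\bullet1$.

Suppose $K=1+\hbar^nK_n+\cdots$, and let $\bar\Delta$ be the reduced coproduct. Then $(\bar\Delta\otimes1)K_n=(1\otimes\bar\Delta)K_n$. Use $H^0\cong T^c(\mathfrak g)$, and let $\omega_{a,b}\in\mathcal O\otimes\mathfrak g^{\otimes(a+b)}$ be the component of $K_n$ of tensor lengths $a,b\ge1$. The equation says that $\omega_{a+b,c}=\omega_{a,b+c}$. So $\omega_{a,b}$ depends only on $a+b$.

Therefore $K_n=\bar\Delta w$ for the invariant element $w=\sum_b\omega_{1,b}$. Acting by $1-\hbar^nw$ removes $K_n$. Iterating proves the claim.

Applying this to $K=FJ$ shows that every dynamical twist is some $J_g$. Next, $J_{gs}=J_g$ exactly when $s^{0,12}=s^{0,1}s^{01,2}$. The two factors on the right commute, so this is equivalent to $\log s\in\hbar\mathcal P^0$. Thus
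$$\mathcal E/\mathcal S\cong\{\text{dynamical twists for }\Phi\}.$$
Moreover $\Gamma_{gs}=(\Gamma_g)^s$.

By Steps 2, 4 and 5, both sides of Theorem A are in bijection with $\mathcal T\backslash\mathcal E/\mathcal S$.

**Step 6: classical limits.** Let $g=1+\hbar g_1+\cdots\in\mathcal E$ correspond to $r_\hbar=r+O(\hbar)$. Since $e=O(\hbar^2)$ and $F=1+O(\hbar^2)$, we have $dg_1=r$ and
$$J_g=1+\hbar(\Delta g_1-g_1\otimes1-1\otimes g_1)+O(\hbar^2).$$
Proposition 3.1(c) gives $J_g-J_g^{21}=\hbar r+O(\hbar^2)$.

It remains to compute $\mathrm{Alt}\,\Phi_2$. The first coefficient of a twist is a co-Hochschild 2-cocycle of $U\mathfrak g\cong S\mathfrak g$. That complex retracts $GL(\mathfrak g)$-equivariantly onto $\wedge\mathfrak g$, so after an equivalence $J=1+\hbar r/2+\cdots$. Modulo a coboundary, the $\hbar^2$-coefficient of (3) is then
$$\Phi_2=\tfrac12\sum_ih_i\otimes\partial_ir+\tfrac14\big((r^{12}+r^{13})r^{23}-(r^{13}+r^{23})r^{12}\big).$$
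Applying $\mathrm{Alt}$ gives $\mathrm{Alt}\,\Phi_2=\partial r+\frac12[r,r]=Z$. A solution $r$ is always available for this calculation: for $\mathfrak h=\mathfrak g$, equation (1) has a formal solution at the origin [EE1]. This proves Theorem A. $\square$

## 6. Proof of Theorem B

Let $i_1,i_2,i_{12}:\mathfrak g\to\mathfrak g\oplus\mathfrak g$ be the two inclusions and the diagonal, and let $p_1,p_2$ be the projections. We use the same letters for the induced maps of resolutions and their tensor powers. Put
$$\psi=\tfrac12(i_2\otimes i_1-i_1\otimes i_2)t\in\wedge^2(\mathfrak g\oplus\mathfrak g).$$
The pure components of $\frac12[\psi,\psi]$ vanish. Its components of types $(2,1,1)$ and $(1,2,2)$ equal $\frac14[t^{12},t^{13}]=-Z$. By antisymmetry,
$$\tfrac12[\psi,\psi]=i_1Z+i_2Z-i_{12}Z.$$
The element $\psi$ is invariant under the diagonal copy of $\mathfrak g$. By Proposition 3.1(d) and (e), both
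$$e'=i_{12}e+\hbar\psi\qquad\text{and}\qquad e''=i_1e+i_2e$$
solve $dx+x^2=i_1z+i_2z$ in $H(\mathfrak g\oplus\mathfrak g)[[\hbar]]$.

For the same reasons, $F'=i_{12}F$ and $F''=i_1F\,i_2F$ satisfy $(\Delta e')^{F'}=e'_{[2]}$ and $(\Delta e'')^{F''}=e''_{[2]}$. Their associators are $\Phi'=i_{12}\Phi$ and $\Phi''=i_1\Phi\,i_2\Phi$. Since $e''$ is invariant under all of $\mathfrak g\oplus\mathfrak g$, statement (11) holds for it.

By Lemma 5.1, $e'=(e'')^g$ for a diagonally invariant $g=1+O(\hbar)$, which we scale so that $\epsilon(g)=1$. Each $p_ag$ fixes $e$, so it lies in $(U\mathfrak g)^{\mathfrak g}[[\hbar]]$. Multiplying $g$ on the left by $(i_1p_1g\cdot i_2p_2g)^{-1}$, we may assume $p_1g=p_2g=1$. Define
$$K=(F'')^{-1}\,\Delta(g)\,F'\,(g\otimes g)^{-1}.$$
This element fixes $e''_{[2]}$, so it lies in $U(\mathfrak g\oplus\mathfrak g)^{\otimes2}[[\hbar]]$. It is normalized and diagonally invariant.

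Compute $(L^{1,23}L^{2,3})^{-1}L^{12,3}L^{1,2}$ from the two expressions $L=F''K=\Delta(g)F'(g\otimes g)^{-1}$. Since $g^{\otimes3}$ commutes with $\Phi'$, this gives
$$\Phi''K^{12,3}K^{1,2}=K^{1,23}K^{2,3}\Phi'.\tag{13}$$

Put $K_{ab}=(p_a\otimes p_b)K$, so that $K_{11}=K_{22}=1$. Define
$$c=K_{12}^{-1}\,\tau\,K_{21}=\tau R,\qquad R=(p_2\otimes p_1)\big((K^{21})^{-1}K\big).$$
As in Step 6, $K-K^{21}=\hbar\psi+O(\hbar^2)$. Hence $R=1+\hbar t/2+O(\hbar^2)$, and $R$ is invariant.

We check the hexagons. Let $K_{ab,c}$ and $K_{a,bc}$ be the images of $K^{12,3}$ and $K^{1,23}$ under $p_a\otimes p_b\otimes p_c$. For the index triples $211$, $121$ and $112$, equation (13) gives
$$K_{21,1}K_{21}^{1,2}=K_{21}^{1,23}\Phi,\qquad K_{12,1}K_{12}^{1,2}=K_{1,21}K_{21}^{2,3}\Phi,\qquad K_{12}^{12,3}=K_{1,12}K_{12}^{2,3}\Phi.$$
Cocommutativity gives $\tau_{12}K_{21,1}=K_{12,1}\tau_{12}$ and $\tau_{23}K_{1,21}=K_{1,12}\tau_{23}$. Therefore
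$$\Phi\,c_{1,23}\,\Phi=(K_{12}^{2,3})^{-1}\tau_{23}\,K_{1,21}^{-1}K_{12,1}\,\tau_{12}K_{21}^{1,2}=c_{23}\,\Phi\,c_{12}.$$
In the same way, the triples $221$, $212$ and $122$ give
$$\Phi^{-1}c_{12,3}\,\Phi^{-1}=(K_{12}^{1,2})^{-1}\tau_{12}\,K_{21,2}^{-1}K_{2,12}\,\tau_{23}K_{21}^{2,3}=c_{12}\,\Phi^{-1}c_{23}.$$
Thus $(\Phi,R)$ is quasitriangular. In particular, $c_{12}$ and $\Phi^{-1}c_{23}\Phi$ satisfy the braid relation.

Let $J$ be a dynamical twist and put $Y=J^{0,12,3}J^{0,1,2}$. The invariance of $R$ and equation (3) give
$$Y^{-1}c_{12}Y=\tau_{12}\mathcal R^{0,1,2},\qquad Y^{-1}\Phi^{-1}c_{23}\Phi\,Y=\tau_{23}\mathcal R^{01,2,3}.$$
These two operators therefore satisfy the braid relation. Moving the flips to the left turns it into
$$\mathcal R^{03,1,2}\,\mathcal R^{0,1,3}\,\mathcal R^{01,2,3}=\mathcal R^{0,2,3}\,\mathcal R^{02,1,3}\,\mathcal R^{0,1,2},$$
which is the stated equation. $\square$

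## 7. Proof of Corollary C

Take $\mathfrak h$ abelian, $Z=0$ and $\Phi=1$. Xu's quantizations are the normalized zero-weight solutions of
$$\mathcal F^{12,3}(\lambda)\,\mathcal F^{12}(\lambda-\tfrac\hbar2h^{(3)})=\mathcal F^{1,23}(\lambda)\,\mathcal F^{23}(\lambda+\tfrac\hbar2h^{(1)})$$
with $\mathcal F-\mathcal F^{21}=\hbar r+O(\hbar^2)$.

The diagonal copy of $\mathfrak h$ is central in $A_n(U\mathfrak g)$. So shifting $\lambda$ by $\frac\hbar2(h^{(1)}+\dots+h^{(n)})$ is an algebra automorphism. It turns the equation above into (3), for
$$J(\lambda)=\mathcal F\big(\lambda+\tfrac\hbar2(h^{(1)}+h^{(2)})\big).$$
It also turns the equivalence of [X1, Definition 6.1] into (4), and it preserves first-order terms.

For abelian $\mathfrak h$, formula (2) is Xu's gauge transformation $r\mapsto\mathrm{Ad}_ur-\sum_ih_i\wedge(\partial_iu)u^{-1}$, with $u=\exp f$. The corollary is now Theorem A, restricted to the classes with classical limit $r$. $\square$
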